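\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\nb}{\bar n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Steady heat conduction in an anharmonic chain]{The exponent $1/3$ for steady heat conduction in an anharmonic chain with evanescent flip noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A chain of $N$ oscillators with exponential interactions is placed between two thermostats. It is perturbed by an exchange noise of order one and by an energy conserving flip noise of intensity $\gamma$. We prove that the conductivity of the steady state is of order $\gamma^{-1/3}$, up to logarithms, in the whole range $\gamma\ge 1/N$. It thus reaches the Kardar--Parisi--Zhang value $N^{1/3}$ at the point where the flips cease to damp a sound wave crossing the chain. For weaker flips, and with no flips at all, it lies between $N^{2/9}$ and $N^{5/9}$, again up to logarithms. The anharmonicity and the temperature are fixed and arbitrary.
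\end{abstract}

\maketitle

\section{Introduction}

When a momentum conserving chain of $N$ oscillators connects two thermostats, its conductivity $\kappa_N$ is observed to diverge with $N$ \cite{LLP}. For a generic anharmonic interaction, hydrodynamic arguments predict $\kappa_N\sim N^{1/3}$, because the sound waves belong to the Kardar--Parisi--Zhang (KPZ) class \cite{NR,vB,Sp,SS}. Doyon \cite{Do} has derived bounds with the KPZ exponents from clustering assumptions.

Rigorous results mostly concern harmonic chains with a conservative noise, for which the exponent is $1/2$. We refer to \cite{BBO,BGJ,JKO} for closed systems and to \cite{LMP,KO} for systems with thermostats. Bernardin, Gon\c calves, Jara, Sasada and Simon \cite{BGJSS} added a flip noise of small intensity $\gamma$, which restores normal conduction. They found a conductivity of order $\gamma^{-1/2}$ and a crossover to superdiffusion, later completed in \cite{BGJS}. The exponent $1/3$ is a nonlinear effect and is absent from these models.

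For anharmonic chains the closest result is due to Bernardin and Gon\c calves \cite{BG}. They treat the chain of \cite{BerSto} with exponential interactions and exchange noise, and bound the Green--Kubo integral with Laplace parameter $z$ from below by $z^{-1/4}$. Discarding the Hamiltonian part gives the upper bound $z^{-1/2}$. These are the resolvent exponents of \cite{LQSY,QV2}. Chains with flips of fixed intensity have a finite Green--Kubo conductivity \cite{BO}. The published proofs of the exponent $1/3$ that we know use monotonicity, exact formulas, or comparison with a solvable model \cite{BS,BQS,QV1,LNS}. For the steady state of the exponential chain, the simulations of \cite{BerSto} gave an exponent depending on the noise, and \cite{BG} points out that its relation to the Green--Kubo exponent is unproved.

In this work we study that steady state, with the two noises of \cite{BGJSS}. For $\gamma=cN^{-b}$ and $0<b\le1$ we prove that $\kappa_N=N^{b/3+o(1)}$, whatever the strength of the exchange noise. To our knowledge, no divergence exponent had been determined before for the steady state of an anharmonic chain. For $b>1$, and for $\gamma=0$, we prove divergence as a power of $N$, but our two bounds do not match.

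The proof rests on an approximate fluctuation-dissipation equation for the current. We first solve its Gaussian counterpart, using the free energy of the sum of two Brownian motions averaged over one of them. The averaging makes the solution a polynomial of logarithmic degree, up to negligible errors. This allows us to transfer it to the chain with logarithmic losses only. When the flips are too weak to absorb the remainder, a positive commutator estimate shows that the thermostats do so.

Several ingredients come from elsewhere. The Laguerre expansion and the variational method are those of \cite{BG,LQSY}, and comparing resolvents with a reference model is the idea of \cite{QV1}. Our Gaussian solution is suggested by the Hopf--Cole duality for the Burgers equation. Gaussian integration by parts for polymer measures is used in \cite{GK}, and the Gibbs measure of a sum of two Brownian bridges appears in \cite{DGK}. The relation in Lemma \ref{lem:flat}(a) is the Bethe ansatz boundary condition of the exclusion process \cite{Sch}. The commutator argument follows the classical pattern of Morawetz and Mourre.

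\section{Model and notations}

Let $V(\eta)=e^{-\eta}+\eta-1$ and $\Lambda=\{1,\dots,N\}$. On $\R^\Lambda$ the Liouville operator is
\[
A=\sum_{x\in\Lambda}\big(V'(\eta_{x+1})-V'(\eta_{x-1})\big)\partial_{\eta_x},\qquad V'(\eta_0)=V'(\eta_{N+1})=0 .
\]
Its flow conserves the energy $\sum_xV(\eta_x)$ and the Lebesgue measure. The exchange noise is $S^{\rm exch}F=\sum_{x<N}(F\circ s_x-F)$, where $s_x$ exchanges $\eta_x$ and $\eta_{x+1}$.

For $\eta\neq0$, let $\eta^*$ be the other point with $V(\eta^*)=V(\eta)$. The flip noise $S^{\rm flip}$ replaces each $\eta_x$ by $\eta_x^*$ at rate
\[
|V'(\eta_x)|\big/\big(|V'(\eta_x)|+|V'(\eta_x^*)|\big).
\]
For an even potential this is the usual sign flip. We have $S^{\rm flip}=\sum_x(K_x-1)$, where $K_x$ is the conditional expectation, under any measure $\propto e^{-\beta\sum V}d\eta$, given $V(\eta_x)$ and the other coordinates. In particular $K_xV'(\eta_x)=0$.

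Let $E_x^\beta$ be the integration of $\eta_x$ with respect to $\mu_\beta(d\eta)\propto e^{-\beta V(\eta)}d\eta$. The generator of the chain is
\[
L_\delta=A+\lambda S^{\rm exch}+\gamma S^{\rm flip}+(E_1^{\beta-\delta}-1)+(E_N^\beta-1).
\]
Here $\beta,\lambda>0$ are fixed and $\gamma\in[0,1]$. We show in Section \ref{sec:lr} that for small $\delta$ there is a unique steady state with a density in $\mathbf L^2(\mu_\beta^{\otimes N})$. Let $\mathcal J_\delta$ be the mean energy it receives from the left thermostat per unit time. The conductivity is
\[
\kappa_N(\gamma)=\lim_{\delta\to0}\frac{N\mathcal J_\delta}{(\beta-\delta)^{-1}-\beta^{-1}} .
\]

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and the norm of $\mathbf L^2(\mu_\beta^{\otimes N})$, and $E_x=E_x^\beta$. Then $L_0=A-B$, with $A$ skew-adjoint and $B\ge0$ bounded. We set $\|F\|_{\pm1}^2=\la F,B^{\pm1}F\ra$, the negative norm being used for centered $F$.

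As in \cite{BG}, we change variables:
\[
\alpha=\beta,\qquad \xi_x=\alpha e^{-\eta_x},\qquad u_x=\xi_x-\alpha=-\alpha V'(\eta_x).
\]
The $\xi_x$ are independent Gamma variables with shape $\alpha$ and scale $1$, and
\[
\alpha A=\sum_x\xi_x(u_{x+1}-u_{x-1})\partial_{\xi_x}.
\]
The total Hamiltonian current is a multiple of $W_N=\sum_{x<N}u_xu_{x+1}$.

We also use the ring $T=\Z/M\Z$ without thermostats. There we keep the same notations and set
\[
W=\sum_{x\in T}u_xu_{x+1},\qquad \cD(F)=\sum_{x\in T}\|F\circ s_x-F\|^2 .
\]
In both geometries, $\Pi_n$ is the orthogonal projection on the span of the products $u_{x_1}\cdots u_{x_n}$ over distinct sites. It commutes with all the noises, and $S^{\rm flip}\Pi_n=-n\Pi_n$.

\section{Statement of the results}

Constants depend only on $\beta$ and $\lambda$.

\begin{theorem}\label{th:1}
There exist $C,\gamma_0>0$ such that, for $0<\gamma\le\gamma_0$ and all $N\ge1/\gamma$,
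\[
\gamma^{-1/3}|\log\gamma|^{-C}\le\kappa_N(\gamma)\le\gamma^{-1/3}|\log\gamma|^{C}.
\]
\end{theorem}

\begin{theorem}\label{th:2}
There exist $C,N_0$ such that the following holds. Let $N\ge N_0$, $0\le\gamma\le1/N$ and $\vartheta=\min\{(N\gamma)^{-1},N^{1/3}\}$. Then
\[
\vartheta^{-1/3}N^{1/3}(\log N)^{-C}\le\kappa_N(\gamma)\le\vartheta^{2/3}N^{1/3}(\log N)^{C}.
\]
In particular $N^{2/9-o(1)}\le\kappa_N(0)\le N^{5/9+o(1)}$.
\end{theorem}

Thus $\kappa_N=N^{1/3+o(1)}$ whenever $\gamma=N^{-1+o(1)}$. This includes $\gamma=1/(N\log N)$, for which the damping rate of sound due to the flips is negligible compared with the inverse of the crossing time. We expect $N^{1/3}$ for all smaller $\gamma$, but this remains open.

The same estimates control the Green--Kubo integral of the closed chain.

\begin{theorem}\label{th:3}
There exists $C$ such that, if $\varepsilon>0$, $\gamma\ge0$, $z=\varepsilon+\gamma$ is small enough and $M\ge1/z$, then on the ring
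\[
z^{-1/3}|\log z|^{-C}\le\frac1M\big\la W,(\varepsilon-A-\lambda S^{\rm exch}-\gamma S^{\rm flip})^{-1}W\big\ra\le z^{-1/3}|\log z|^{C}.
\]
\end{theorem}

For $\gamma=0$ this closes the gap between the exponents $1/4$ and $1/2$, uniformly in the size of the ring. Together with Theorem \ref{th:1}, it shows that the steady state exponent and the Green--Kubo exponent agree for $\gamma\ge1/N$.

\section{The conductivity of the steady state}

\subsection{The fluctuation-dissipation equation}

For a small parameter $z>0$ we set
\[
\nb=\lceil10\log(1/z)\rceil,\qquad \cE=(Mz^{-1/3})^{1/2}.
\]
We write $X\lesssim Y$ if $X\le C|\log z|^CY$, where $C$ depends on $\beta$ and $\lambda$ only. The next result is proved in Sections \ref{sec:gauss} and \ref{sec:lift}.

\begin{proposition}\label{prop:fd}
Let $z$ be small enough and $M\ge3z^{-2/3}$. On the ring there are centered, translation invariant polynomials $g,\tilde g$ in $\xi$, of degree less than $\nb$, such that:
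\begin{enumerate}[(i)]
\item $z\|g\|^2+\cD(g)+z\|\tilde g\|^2+\cD(\tilde g)\lesssim\cE^2$;
\item for every square integrable $F$,
\[
|\la W-Ag,F\ra|+|\la A\tilde g,F\ra|\lesssim\cE\Big(\cD(F)+z\sum_{n=1}^{\nb}\|\Pi_nF\|^2\Big)^{1/2};
\]
\item $\la W,\tilde g\ra\ge c\,\cE^2$ for a constant $c>0$.
\end{enumerate}
\end{proposition}

We often use that a polynomial $Y$ of degree at most $\nb$ satisfies
\begin{equation}\label{eq:deg}
\sum_x\|Y-E_xY\|^2\le\nb\|Y\|^2,\qquad \cD(Y)\le8\nb\|Y\|^2 .
\end{equation}

\subsection{Linear response}\label{sec:lr}

Carrying the site $x$ to the site $1$ by successive exchanges gives $\|F-E_xF\|^2\le CN\|F\|_1^2$. By the Efron--Stein inequality,
\begin{equation}\label{eq:gap}
\operatorname{Var}F\le CN^2\|F\|_1^2 .
\end{equation}
Let $e_x$ be the centered energy of the site $x$ and $\chi=\|e_x\|^2$. We have $L_\delta^*=L_0^*+(\delta e_1+O(\delta^2))E_1$, where the perturbation is bounded, of norm $O(\delta)$, and takes centered values. By \eqref{eq:gap}, for small $\delta$ the semigroup of $L_\delta^*$ contracts centered functions exponentially fast. Hence there is a unique stationary density in $\mathbf L^2$, equal to $1+\delta(-L_0^*)^{-1}e_1+O(\delta^2)$. It follows that
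\[
\mathcal J_\delta=\delta\big(\chi-\la e_1,(-L_0)^{-1}e_1\ra\big)+O(\delta^2).
\]
Let $s=(N-1+2\lambda)^{-1}$ and $H=\sum_x\big(1-\lambda s-(x-1)s\big)e_x$. A direct computation gives $BH=e_1$ and $AH=s\alpha^{-2}W_N$. Also $\la H,W_N\ra=0$. Using $-L_0H=e_1-AH$ and then $-L_0^*H=e_1+AH$, we get
\[
\la e_1,(-L_0)^{-1}e_1\ra=(1-\lambda s)\chi-s^2\alpha^{-4}K,\qquad K:=\la W_N,(-L_0)^{-1}W_N\ra .
\]
This is the Green--Kubo formula for open systems (compare \cite{KDN}). It shows that
\begin{equation}\label{eq:kappa}
C^{-1}\bar K\le N\kappa_N\le C\bar K,\qquad \bar K:=K+N .
\end{equation}

Let $F_s$ and $F_a$ be the half sum and the half difference of $(B-A)^{-1}W_N$ and $(B+A)^{-1}W_N$. Then
\begin{equation}\label{eq:sa}
AF_s=BF_a,\qquad AF_a=BF_s-W_N,\qquad K=\la W_N,F_s\ra=\|F_s\|_1^2+\|F_a\|_1^2 .
\end{equation}
For any two polynomials $g,\tilde g$ this gives
\begin{equation}\label{eq:var}
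K=\la W_N-Ag,F_s\ra-\la g,BF_a\ra,\qquad \la W_N,\tilde g\ra=\la BF_s,\tilde g\ra+\la F_a,A\tilde g\ra .
\end{equation}

\subsection{Absorption of sound}

The flips give at once
\begin{equation}\label{eq:flip}
\gamma\sum_{n\ge1}\|\Pi_nF\|^2\le\|F\|_1^2 .
\end{equation}
The next lemma replaces this bound when $\gamma$ is very small. It expresses that sound is carried to a thermostat.

\begin{lemma}\label{lem:mor}
For $F\in\{F_s,F_a\}$ and any $\gamma\in[0,1]$,
\[
Q^2:=\sum_{n\ge1}n^{-8}\|\Pi_nF\|^2\le CN^{4/3}\bar K .
\]
\end{lemma}

\begin{proof}
Write $G_n=\Pi_nF=\sum_{|I|=n}G(I)\prod_{x\in I}(u_x/\sqrt\alpha)$. We write $I\to I'$ if $I'\subset\Lambda$ is obtained from $I$ by moving one point one step to the right, onto an empty site. Then
\[
\|G_n\|_1^2=\lambda\sum_{I\to I'}(G(I')-G(I))^2+\gamma n\|G_n\|^2+\sum_{I\ni1}G(I)^2+\sum_{I\ni N}G(I)^2\le\bar K .
\]

We first bound $c(G_n)^2:=\sum_x\sum_{I\ni x,x+1}G(I)^2$. Fix $i<n$. Let $\theta$ move the $n-i$ largest points of $I$ one step to the right, and put $G(\theta I)=0$ if $N\in I$. Moving these points one at a time, we get $\|G_n\circ\theta-G_n\|\le Cn\|G_n\|_1$. The orbits of $\theta$ start at the sets whose $i$-th and $(i+1)$-th points are adjacent. We telescope $G^2$ along these orbits and sum over $i$, which gives
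\begin{equation}\label{eq:c}
c(G_n)^2\le Cn^2\|G_n\|\,\|G_n\|_1\le Cn^6Q\bar K^{1/2}.
\end{equation}

Define $G_n'$ by $G'(I)=n^{-8}G(I)\sum_{x\in I}x/N$. By \eqref{eq:gap},
\[
\|G'_n\|_1\le Cn^{-7}\bar K^{1/2},\qquad c(G_n')\le n^{-7}c(G_n).
\]
For each bond, write $G_n'=Y_0+u_xY_1+u_{x+1}Y_2+u_xu_{x+1}Y_3$, where the $Y_i$ do not depend on $\xi_x,\xi_{x+1}$. Then $\alpha AG_n'$ is the sum over the bonds of
\[
\alpha(u_{x+1}Y_1-u_xY_2)+u_xu_{x+1}(Y_1-Y_2)+(\xi_xu_{x+1}^2-\xi_{x+1}u_x^2)Y_3 .
\]
We pair these three terms with $F$. The second contributes at most $Cc(G_{n+1})\|G_n'\|_1$. The third is odd under $s_x$, so it contributes at most $Cc(G_n')\|F\|_1$. The first contributes
\[
-\frac{\alpha}{Nn^8}\sum_{I\to I'}G(I)G(I')\le-\frac{\alpha}{Nn^8}\Big(\frac12\|G_n\|^2-C\bar K\Big),
\]
because every set not containing $N$ has a point which can move to the right.

On the other hand, \eqref{eq:sa} gives
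\[
\Big|\sum_n\la F,AG_n'\ra\Big|\le C\bar K+C\sqrt N\,c(G_2).
\]
Summing over $n$ and using \eqref{eq:c}, we find $Q^2/N\le C\bar K+CQ^{1/2}\bar K^{3/4}$. The lemma follows.
\end{proof}

\subsection{Proof of the theorems}

Let $\tau=\min\{\gamma^{-1},N^{4/3}\}$. By \eqref{eq:flip} and Lemma \ref{lem:mor},
\begin{equation}\label{eq:tau}
\sum_{n=1}^{\nb}\|\Pi_nF\|^2\lesssim\tau\bar K,\qquad F\in\{F_s,F_a\}.
\end{equation}
We embed $\Lambda$ in the ring $\{0,\dots,N+1\}$, so that $M=N+2$, and denote by $A_T$ the Liouville operator of the ring. Let $g,\tilde g$ be given by Proposition \ref{prop:fd}. Let $g_N,\tilde g_N$ be their conditional expectations given $(\xi_x)_{x\in\Lambda}$. Set
\[
\Theta^2=Nz^{-1/3}(1+z\tau)+(1+N\gamma)z^{-4/3}.
\]
By \eqref{eq:deg} and translation invariance, $\|g-E_xg\|^2\lesssim z^{-4/3}$ for every $x$, and likewise for $\tilde g$. Since $K_x\ge E_x$, this gives $\|g_N\|_1+\|\tilde g_N\|_1\lesssim\Theta$.

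Let $D_x=\xi_x\partial_{\xi_x}$. For a polynomial $F$ on $\Lambda$ we have $\alpha(A_T-A)F=u_{N+1}D_NF-u_0D_1F$. Therefore
\[
\alpha\la Ag_N-A_Tg,F\ra=\la u_{N+1}g,D_NF\ra-\la u_0g,D_1F\ra .
\]
The last scalar product equals $\la D_1^*Y,F-E_1F\ra$, where $Y$ is the conditional expectation of $u_0g$ given $(\xi_x)_{x\in\Lambda}$. We have $\|Y\|\le C\|g-E_0g\|$. The Laguerre polynomials $H_m$ of Section \ref{sec:lag} satisfy $\xi H_m'=mH_m+(\alpha+m-1)H_{m-1}$, so $D_1$ has norm at most $C\nb$ on polynomials of degree at most $\nb$. Since $D_1^*=u_1-D_1$ raises the degree by one, $\|D_1^*Y\|\lesssim\|Y\|$. The other end is treated in the same way, and by density
\[
|\la Ag_N-A_Tg,F\ra|\lesssim z^{-2/3}\|F\|_1
\]
for all square integrable $F$ on $\Lambda$. The same bound holds for $\tilde g$.

For such $F$ we also have $\la W,F\ra=\la W_N,F\ra$. Moreover $\cD(F)\le C\|F\|_1^2$, because $\|F\circ s_0-F\|\le2\|F-E_1F\|$ and similarly at the other end. So Proposition \ref{prop:fd}(ii) and \eqref{eq:tau} give
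\[
|\la W_N-Ag_N,F_s\ra|+|\la A\tilde g_N,F_a\ra|\lesssim\Theta\bar K^{1/2}.
\]
Finally, $\la W_N,\tilde g_N\ra=\frac{N-1}M\la W,\tilde g\ra\ge c'Nz^{-1/3}$. Inserting these bounds in \eqref{eq:var}, we obtain
\begin{equation}\label{eq:final}
N^2z^{-2/3}\Theta^{-2}\lesssim\bar K\lesssim\Theta^2 .
\end{equation}

For Theorem \ref{th:1} take $z=\gamma$. Then $\Theta^2\le CN\gamma^{-1/3}$, and we conclude by \eqref{eq:kappa}.

For Theorem \ref{th:2} we have $\tau=N\vartheta$, and we take $z=N^{-1}\vartheta^{-1/2}$. Then $z^{-2/3}\le N^{7/9}$, so Proposition \ref{prop:fd} applies. Moreover $\Theta^2\le CN^{4/3}\vartheta^{2/3}$, and \eqref{eq:final} gives the two bounds.

For Theorem \ref{th:3}, use \eqref{eq:sa} and \eqref{eq:var} on the ring, with $W$ in place of $W_N$ and $B=\varepsilon-\lambda S^{\rm exch}-\gamma S^{\rm flip}$. Here
\[
\cD(F)+z\sum_{n\ge1}\|\Pi_nF\|^2\le C\|F\|_1^2,\qquad \|g\|_1+\|\tilde g\|_1\lesssim\cE .
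\]
Hence $K\lesssim\cE K^{1/2}$ and $\cE^2\lesssim\cE K^{1/2}$. \qed

\section{The Gaussian equation}\label{sec:gauss}

A \emph{kernel} on the circle $\R/M\Z$ is a sequence $G=(G_n)_{n\ge1}$ of symmetric functions of $n$ variables. Its \emph{degree} is the largest $n$ with $G_n\ne0$. We set
\[
\varpi_n=(\alpha^n/n!)^{1/2},\qquad \la f,G\ra=\sum_n\varpi_n^2\la f_n,G_n\ra,
\]
and define $\|G\|$ and $\la\nabla f,\nabla G\ra$ with the same weights. For a single function, norms are the unweighted $\mathbf L^2$ norms. Let $\sC G_n(y,x)=G_n(y,y,x)$, where $x$ stands for $n-2$ variables. The usual trace inequality reads $\|\sC G_n\|\le C(\|G_n\|+\|\nabla G_n\|)$. Define
\[
w(G)=\alpha^2\!\int \sC G_2,\qquad
b(f,G)=\sum_{n\ge2}\frac{\alpha^n}{(n-2)!}\Big(\la\partial_1f_{n-1},\sC G_n\ra-\la\sC f_n,\partial_1G_{n-1}\ra\Big).
\]
These forms represent the current and the Burgers nonlinearity in the Wiener chaos of white noise. Note that $b$ is antisymmetric.

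\begin{proposition}\label{prop:gauss}
Let $\ell$ be large and $M>2\ell$. There are translation invariant kernels $f$ and $r$, with $f_1=0$, such that for every $H^1$ kernel $G$ of finite degree,
\begin{equation}\label{eq:gauss}
w(G)-b(f,G)=\la\nabla f,\nabla G\ra+\la r,G\ra .
\end{equation}
Moreover,
\begin{gather}
\sum_n2^n\varpi_n^2\big(\|f_n\|^2+\|\nabla f_n\|^2\big)\le CM\ell^2,\label{eq:decay}\\
\|r\|^2\le CM/\ell,\qquad\|\nabla f\|^2\le CM\sqrt\ell,\qquad cM\sqrt\ell\le w(f)\le CM\sqrt\ell .\label{eq:sizes}
\end{gather}
\end{proposition}

\begin{proof}
\textsc{Construction.} Let $X_1,X_2$ be independent two-sided Brownian motions of variance $\alpha$ per unit length. Put $X=X_1+X_2$ and $X^*=\sup_{[-\ell,\ell]}|X|$. On $(-\ell,\ell)$ define
\[
\varphi(y)=(1-y^2/\ell^2)^{\sqrt\ell},\qquad a=-\varphi'/\varphi,
\]
\[
Z=\int e^X\varphi,\qquad \pi=e^X\varphi/Z,\qquad\bar\pi(y)=\int_y^\infty\pi ,
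\]
with $\varphi=\pi=0$ outside this interval.

Let $Y$ be a square integrable functional of $X|_{[-\ell,\ell]}$. For a smooth function $m$, let $Y^m$ be its value at $X+\int_0^\cdot m$. The expansion
\[
\E Y^m=\sum_{n\ge0}\frac1{n!}\la[Y]_n,m^{\otimes n}\ra
\]
defines symmetric functions $[Y]_n$ supported in $[-\ell,\ell]^n$. They are the Wiener chaos coefficients of $Y$, so that
\begin{equation}\label{eq:chaos}
\E Y^2=\sum_n2^n\varpi_n^2\|[Y]_n\|^2,\qquad \E\big[\E[Y|X_1]^2\big]=\sum_n\varpi_n^2\|[Y]_n\|^2 .
\end{equation}
The first derivative of $\log Z^m$ with respect to $m(y)$ is $\bar\pi^m(y)-\mathbf 1_{y<0}$. The second derivative is $\bar\pi^m(y\vee y')(1-\bar\pi^m(y\wedge y'))$. Hence, for $n\ge2$,
\begin{equation}\label{eq:der}
\partial_1[\log Z]_n(y,\cdot)=-[\pi(y)]_{n-1},\qquad \sC[\log Z]_n(y,\cdot)=[\bar\pi(y)(1-\bar\pi(y))]_{n-2}.
\end{equation}
Put
\[
\mathcal R=\int(a^2-a')\pi-\alpha\int a'\,\bar\pi(1-\bar\pi).
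\]
On the circle we define $f_n$ (for $n\ge2$) and $r_n$ (for $n\ge1$) by integrating $[\log Z]_n$ and $[\mathcal R]_n$ over all translations $s\in[0,M)$.

\smallskip
\textsc{The equation.} Let $p=\E\pi^m$ and $\varsigma=\E[\bar\pi^m(1-\bar\pi^m)]$. We claim that
\begin{equation}\label{eq:ward}
(m-a)p=(p+\alpha\varsigma)' .
\end{equation}
Replace $X$ by its convolution $X_\epsilon$ with an even approximation of the identity, and let $\pi_\epsilon$ be the corresponding version of $\pi^m$. Then $\pi_\epsilon'=(X_\epsilon'+m-a)\pi_\epsilon$. Gaussian integration by parts gives
\[
\E[X_\epsilon'(y)\pi_\epsilon(y)]=-\E\Big[\pi_\epsilon(y)\int\pi_\epsilon(x)\operatorname{Cov}\big(X_\epsilon'(y),X_\epsilon(x)-X_\epsilon(y)\big)dx\Big].
\]
The covariance is bounded by $\alpha$ and tends to $\alpha\operatorname{sgn}(x-y)$. So the right side tends to $-\alpha\E[\pi^m(2\bar\pi^m-1)]=-\alpha\varsigma'$, which proves \eqref{eq:ward}.

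Multiply \eqref{eq:ward} by $m+a$ and integrate. There are no boundary terms, since $p$ and $\varsigma$ vanish at $\pm\ell$ to order at least $\sqrt\ell$. We obtain
\[
\int m^2p+\int m'(p+\alpha\varsigma)=\E\mathcal R^m .
\]
We take the part of degree $n$ in $m$ and polarize. For smooth symmetric $G_n$ this gives
\[
\frac{\la[\pi]_{n-2},\sC G_n\ra}{(n-2)!}+\frac{\big\la[\pi]_{n-1}+\alpha\sC[\log Z]_{n+1},\partial_1G_n\big\ra}{(n-1)!}=\frac{\la[\mathcal R]_n,G_n\ra}{n!},
\]
where the first term is absent for $n=1$. Now integrate over translations, multiply by $\alpha^n$ and sum over $n$. The function $[\pi]_0$ integrates to $1$ and produces $w(G)$. By \eqref{eq:der} the other terms give \eqref{eq:gauss}. The identity extends to $H^1$ kernels by density and \eqref{eq:decay}, which we prove next.

\smallskip
\textsc{Estimates.} By the Cauchy--Schwarz inequality, integration over translations multiplies the squared norm of a function supported in $[-\ell,\ell]^n$ by at most $2\ell M$. We have
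\[
\ell\,e^{-X^*}(3/4)^{\sqrt\ell}\le Z\le2\ell\, e^{X^*},
\]
so $\E(\log Z)^2\le C\ell$. Restrict the integral defining $Z$ to the unit interval starting at $y$ and pointing to the origin. This gives $\pi(y)\le2\exp(\operatorname{osc}_{[y-1,y+1]}X)$, so $\E\int\pi^2\le C\ell$. With \eqref{eq:chaos} and \eqref{eq:der}, this proves \eqref{eq:decay}.

Let $\Upsilon=\int\pi\varphi^{-2/\sqrt\ell}$. By Jensen's inequality,
\[
\Upsilon\le\Big(Z^{-1}\int_{-\ell}^\ell e^X\Big)^{2/\sqrt\ell}\le Ce^{4X^*/\sqrt\ell},
\]
so the moments of $\Upsilon$ are bounded uniformly in $\ell$. We have
\[
a^2\le4\ell^{-1}\varphi^{-2/\sqrt\ell},\qquad 0<a'\le4\ell^{-3/2}\varphi^{-2/\sqrt\ell}.
\]
Thus the first term of $\mathcal R$ is bounded by $C\Upsilon/\ell$.

For the second term we integrate by parts in $X_2$ only. For bounded deterministic $\theta$,
\begin{equation}\label{eq:ibp}
\alpha\,\E\Big[\int\theta\,\bar\pi(1-\bar\pi)\,\Big|\,X_1\Big]=\E\Big[\int\pi(y)\Big(\int_0^y\theta\,dX_2\Big)dy\,\Big|\,X_1\Big].
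\end{equation}
Take $\theta=\min(a',k)$ and let $k\to\infty$. Since $\theta$ is nondecreasing in $|y|$, the inner integral is at most $2a'(y)\sup_{[-\ell,\ell]}|X_2|$ in absolute value. Hence $\E[\mathcal R|X_1]$ has $\mathbf L^2$ norm at most $C/\ell$. By \eqref{eq:chaos}, $\|r\|^2\le CM/\ell$.

By \eqref{eq:der}, by \eqref{eq:ibp} with $\theta=1$, and by symmetry,
\[
w(f)=\tfrac12\alpha M\,\E\int\pi X\le CM\sqrt\ell .
\]
The convexity of $s\mapsto\log\int e^{sX}\varphi$ gives $\int\pi X\ge\log Z-\log2\ell$. For small fixed $\delta$, Jensen's inequality gives
\[
\log Z\ge-2\delta^2\sqrt\ell+\max\Big\{\int_0^1X,\int_{\delta\ell-1}^{\delta\ell}X\Big\}.
\]
The maximum has expectation at least $c\sqrt{\delta\ell}$. Choosing $\delta$ small, we get $w(f)\ge cM\sqrt\ell$.

Finally, \eqref{eq:decay} allows us to take $G=f$ in \eqref{eq:gauss}. Since $b(f,f)=0$, we get
\[
\|\nabla f\|^2=w(f)-\la r,f\ra\le CM\sqrt\ell .\qedhere
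\]
\end{proof}

\section{From the Gaussian equation to the chain}\label{sec:lift}

Let $\ell=z^{-2/3}$ or $\ell=z^{-2/3}/K_0$, where the constant $K_0\ge1$ is chosen at the end. From now on $f$ is the kernel of Proposition \ref{prop:gauss} with its components of degree $n\ge\nb$ removed. By \eqref{eq:decay}, the removed part has squared $H^1$ norm at most $CMz^4$. Therefore, for $G$ of degree at most $\nb$,
\begin{equation}\label{eq:G}
z\|f\|^2+\|\nabla f\|^2\lesssim\cE^2,\qquad|w(G)-b(f,G)|\lesssim\cE\big(\|\nabla G\|+\sqrt z\,\|G\|\big).
\end{equation}

Kernels on the lattice $T$ are defined as on the circle. For them, $\nabla_j$ is the forward difference in the $j$-th variable, and $\delta_j$ is the difference of the values at $y_j+1$ and $y_j-1$. A lattice kernel $\psi$ acts linearly on polynomials in formal variables $(t_x)_{x\in T}$ by
\[
\psi[t_{x_1}\cdots t_{x_n}]=\psi_n(x_1,\dots,x_n),\qquad\psi[1]=0 .
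\]
For a tuple $m=(m_1,\dots,m_k)$ of positive integers we put
\[
n=\sum_jm_j,\qquad d=n-k,\qquad\psi^m(y)=\psi\big[t_{y_1}^{m_1}\cdots t_{y_k}^{m_k}\big],\quad y\in T^k .
\]
Thus $\psi^m$ is the restriction of $\psi_n$ to a diagonal of codimension $d$. If $\fq$ is a partition of $\{1,\dots,n\}$ with classes of sizes $m_j$, we also write $\psi^\fq$ and $d(\fq)$. There are at most $\nb^{2d}$ partitions with $d(\fq)=d$. Constants implied by $\lesssim$ never depend on $m$.

Let $\sP$ be the projection on the Fourier modes whose wave numbers all lie in $[-1,1]$. It acts on the lattice and on the circle, and we identify its two ranges isometrically by restriction.

\subsection{Staggered averages}

Let $R=\nb^{20}$, and cut $T$ into intervals, called blocks, of lengths between $R$ and $2R$. We identify the site $x$ with the cell $[x-\frac12,x+\frac12)$. Define $\hat f_n$ on $T^n$ by averaging $f_n$, in its $j$-th variable, over the blocks \emph{shifted by $j$ sites}, for each $j\le n$. Let $f^\flat$ be the average of $\hat f$ over permutations of the variables and translations of $T$. We write $f^m$ for $(f^\flat)^m$.

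\begin{lemma}\label{lem:flat}
The kernel $f^\flat$ has the following properties.
\begin{enumerate}[(a)]
\item $f^\flat[(t_{x+1}-t_x)^2P]=0$ for every site $x$ and every polynomial $P$.
\item $\varpi_n\|f^m\|\le R^{-d/2}\|f\|$ and $\varpi_n\|\nabla f^m\|\lesssim R^{-d/2}\|\nabla f\|$.
\item $\|f^\flat-\sP f\|\lesssim\|\nabla f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $\hat f$, with its variables in any order. Since $n<R$, two different variables never have a block boundary at the same bond. Hence $\nabla_i\nabla_j\hat f_n=0$ when $i\ne j$ and $x_i=x_j$. This is (a).

Suppose that a function is constant on intervals of length at least $R$ in one variable. Substituting for this variable a function of the others multiplies its norm by at most $R^{-1/2}$. This gives the first bound of (b). A difference of $f^m$ in one variable is a sum of at most $n$ restrictions of functions $\nabla_j\hat f_n$ to shifted diagonals. Each $\nabla_j\hat f_n$ is constant on blocks in all the other variables, and $\|\nabla_j\hat f_n\|\le C\sqrt R\,\|\partial_jf_n\|$. Keeping $j$ as the representative of its class, we get the second bound.

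For (c), the Poincar\'e inequality gives $\|\hat f-f\|\le CR\|\nabla f\|$ on the circle. Also $\|f-\sP f\|\le\|\nabla f\|$. Finally, $\sP f$ is within $\sqrt{\nb}\,\|\nabla f\|$ of the step function with the same lattice values.
\end{proof}

\subsection{Laguerre polynomials}\label{sec:lag}

Define the polynomials $H_m$ by
\[
\sum_{m\ge0}t^mH_m(\xi)=(1+t)^{-\alpha}e^{\xi t/(1+t)} .
\]
They are orthogonal, $H_1=\xi-\alpha$, and $\|H_m\|^2=(\alpha)_m/m!$ with $(\alpha)_m=\alpha(\alpha+1)\cdots(\alpha+m-1)$. Let $\Psi_t$ be the product of these generating functions over the sites. For a kernel $\psi$ of degree at most $\nb$, we put
\begin{equation}\label{eq:Gamma}
\Gamma\psi=\psi[\Psi_t]=\sum_n\frac1{n!}\sum_\fq\ \sum_{y\text{ distinct}}\psi^\fq(y)H_{\fq,y},\qquad H_{\fq,y}=\prod_jm_j!\,H_{m_j}(\xi_{y_j}).
\end{equation}
For $m\le\nb$ we have $(\alpha)_m\le\alpha^m\nb^{2(m-1)}$. An exchange moves at most two of the distinct sites $y_j$, each by one step. Therefore
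\begin{equation}\label{eq:norms}
\|\Gamma\psi\|^2\le\sum_{n,\fq}\varpi_n^2\nb^{2d(\fq)}\|\psi^\fq\|^2,\qquad
\cD(\Gamma\psi)\le C\sum_{n,\fq}\varpi_n^2\nb^{2d(\fq)}\|\nabla\psi^\fq\|^2 .
\end{equation}
With Lemma \ref{lem:flat}(b), this gives
\begin{equation}\label{eq:i}
z\|\Gamma f^\flat\|^2+\cD(\Gamma f^\flat)\lesssim\cE^2 .
\end{equation}

We have $\partial_{\xi_x}\Psi_t=\frac{t_x}{1+t_x}\Psi_t$ and $\xi_x\Psi_t=(1+t_x)\big(\alpha+(1+t_x)\partial_{t_x}\big)\Psi_t$. It follows that $\alpha A\Psi_t=-\mathcal T\Psi_t$, where
\[
\mathcal T=\alpha\sum_x(1+t_x)(t_{x+1}-t_{x-1})\partial_{t_x}+\sum_x(t_{x+1}-t_x)(1+t_x)(1+t_{x+1})\partial_{t_x}\partial_{t_{x+1}} .
\]
Hence $\alpha A\Gamma f^\flat=-\Gamma\psi$, where from now on $\psi[P]=f^\flat[\mathcal TP]$. This kernel has degree at most $\nb$.

By Lemma \ref{lem:flat}(a), we may compute modulo the squares $(t_{x+1}-t_x)^2$. Modulo these squares,
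\[
s\,t_y^{s-1}(t_{y\pm1}-t_y)\equiv t_{y\pm1}^s-t_y^s .
\]
Applying $\mathcal T$ to $\prod_jt_{y_j}^{m_j}$, we find, for all $y\in T^k$,
\begin{equation}\label{eq:psi}
\begin{split}
\psi^m={}&\alpha\sum_j\delta_jf^m+\alpha\sum_j\frac{m_j}{m_j+1}\,\delta_jf^{m+e_j}\\
&+\sum_{j\ne l}\sum_{i=0}^2\binom2i\frac{m_jm_l}{m_j+m_l-1+i}\,\mathbf 1_{\{y_l=y_j+1\}}\nabla_jf^{m(j,l,i)} .
\end{split}
\end{equation}
Here $m+e_j$ is $m$ with $m_j$ increased by one. The tuple $m(j,l,i)$ is obtained by deleting $m_l$ and replacing $m_j$ by $m_j+m_l-1+i$. The three terms involve diagonals of codimensions $d$, $d+1$ and $d+i$. Each term is an exact difference, which is the purpose of the staggered averages.

\subsection{Contact terms}

Let $\sC^+G_n(y,x)=G_n(y,y+1,x)$. The lattice version of $b$ is
\[
b_T(f^\flat,G)=\sum_{n\ge2}\frac{\alpha^n}{(n-2)!}\Big(\la\nabla_1f^\flat_{n-1},\sC^+G_n\ra-\tfrac12\la\sC f^\flat_n,\delta_1G_{n-1}\ra\Big).
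\]

\begin{lemma}\label{lem:contact}
We have $\|\Gamma\psi\|\lesssim\cE$. For every lattice kernel $G$ of degree at most $\nb$,
\[
|\la\psi,G\ra-b_T(f^\flat,G)|\lesssim\cE\|\nabla G\| .
\]
If $d\ge1$, then for every function $U$ on $T^k$,
\[
\varpi_n|\la\psi^m,U\ra|\lesssim R^{-d/2}\cE\|\nabla U\| .
\]
\end{lemma}

\begin{proof}
Recall that $R\lesssim1$ and $\varpi_n/\varpi_{n\pm1}\lesssim1$. By \eqref{eq:psi} and Lemma \ref{lem:flat}(b), $\varpi_n\|\psi^m\|\lesssim R^{-d/2}\cE$. With \eqref{eq:norms} this gives the first claim.

Now pair \eqref{eq:psi} with $U$, and use Lemma \ref{lem:fourier}.

The first term is at most $Cn^2\|\nabla f^m\|\|\nabla U\|$, by \eqref{eq:t3}.

In the second term we sum by parts. If $d\ge1$, then $f^{m+e_j}$ is obtained by two restrictions from a function $f^{m'}$ of codimension $d-1$. So \eqref{eq:t2} bounds its norm by $\lesssim\sqrt z\,\|f^{m'}\|+\|\nabla f^{m'}\|$.

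In the third term, let $U'$ be the restriction of $U$ to $\{y_l=y_j+1\}$. If $d+i\ge1$, then $f^{m(j,l,i)}$ is a restriction of a function $f^{m'}$ of codimension $d+i-1$. By \eqref{eq:t1},
\[
|\la\nabla_jf^{m(j,l,i)},U'\ra|\le\big\||\nabla_j|^{1/2}f^{m(j,l,i)}\big\|\,\big\||\nabla_j|^{1/2}U'\big\|\le C\|\nabla f^{m'}\|\|\nabla U\| .
\]

By Lemma \ref{lem:flat}(b) and \eqref{eq:G}, all these terms are $\lesssim\varpi_n^{-1}R^{-d/2}\cE\|\nabla U\|$. The only terms left out are, for $d=0$, the second one and the third one with $i=0$. Their sum is $b_T(f^\flat,G)$.
\end{proof}

The Laguerre coefficients of a function $F$ are only defined at distinct sites. The next lemma, proved in Appendix \ref{app:B}, extends them to the diagonals.

\begin{lemma}\label{lem:ext}
Let $F$ be square integrable. There are a polynomial $F'$ and functions $U^\fp$ on $T^k$, indexed by the partitions $\fp$ of $\{1,\dots,n\}$ for $1\le n\le\nb$, where $k$ is the number of classes, such that:
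\begin{enumerate}[(a)]
\item $|\la Y,F-F'\ra|\lesssim\|Y\|\,\cD(F)^{1/2}$ for every polynomial $Y$ of degree at most $\nb$;
\item $U^\fp(y)=\la H_{\fp,y},F'\ra$ when the $y_j$ are distinct;
\item $\|\nabla U^\fp\|^2\lesssim n!\,\alpha^n\,\nb^{3d(\fp)}\cD(F)$;
\item if $d(\fp)=0$, then $U^\fp$ is symmetric and $\|U^\fp\|^2\le2\,n!\,\alpha^n\|\Pi_nF\|^2$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Proposition \ref{prop:fd}}

We estimate $\la W-\Gamma\psi,F\ra$. Since $\|W\|+\|\Gamma\psi\|\lesssim\cE$, we may replace $F$ by $F'$ at a cost $\lesssim\cE\cD(F)^{1/2}$.

Let $G_n=\alpha^{-n}U^\fp$, where $\fp$ is the partition of $\{1,\dots,n\}$ into singletons. Then
\[
\|\nabla G\|^2\lesssim\cD(F),\qquad\|G\|^2\le2\sum_{n=1}^{\nb}\|\Pi_nF\|^2,\qquad\la W,F'\ra=\alpha^2\sum_xG_2(x,x+1).
\]
In \eqref{eq:Gamma} we remove the condition that the $y_j$ be distinct by M\"obius inversion on partitions:
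\[
\la\Gamma\psi,F'\ra=\sum_n\frac1{n!}\sum_{\fp\le\fq}\mu(\fp,\fq)\,\big\la\psi^\fq,U^\fp|_\fq\big\ra .
\]
Here $\fp$ is finer than $\fq$, $U^\fp|_\fq$ is the restriction to the diagonal of $\fq$, and $|\mu(\fp,\fq)|\le\nb^{d(\fq)}$.

The terms with $d(\fq)=0$ add up to $\la\psi,G\ra$. For $d\ge1$ and each $n$, there are at most $2\nb^{4d}$ pairs with $d(\fq)=d$. Moreover $\|\nabla(U^\fp|_\fq)\|\le\sqrt n\,\|\nabla U^\fp\|$. By Lemmas \ref{lem:contact} and \ref{lem:ext}, these terms contribute
\[
\lesssim\cE\cD(F)^{1/2}\sum_{d\ge1}\nb^{13d/2}R^{-d/2}\lesssim\cE\cD(F)^{1/2}.
\]
Lemmas \ref{lem:contact} and \ref{lem:disc} now give
\[
\big|\la W-\Gamma\psi,F\ra-w(\sP G)+b(f,\sP G)\big|\lesssim\cE\cD(F)^{1/2}.
\]
By \eqref{eq:G}, we conclude that
\begin{equation}\label{eq:ii}
|\la W+\alpha A\Gamma f^\flat,F\ra|\lesssim\cE\Big(\cD(F)+z\sum_{n=1}^{\nb}\|\Pi_nF\|^2\Big)^{1/2}.
\end{equation}

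Write $f_{(\ell)}$ to display the dependence on $\ell$. With $\ell=z^{-2/3}$, put
\[
g=-\alpha\Gamma f^\flat_{(\ell)},\qquad\tilde g=\Gamma f^\flat_{(\ell)}-\Gamma f^\flat_{(\ell/K_0)} .
\]
Then (i) follows from \eqref{eq:i}, and (ii) from \eqref{eq:ii}. Finally, $\la W,\Gamma f^\flat\ra=\alpha^2\sum_xf_2^\flat(x,x+1)$. By Lemma \ref{lem:disc} and \eqref{eq:sizes},
\[
\la W,\tilde g\ra\ge\big(c-CK_0^{-1/2}\big)\cE^2-\mathrm{err},\qquad\mathrm{err}\lesssim\sqrt M\,\cE=z^{1/6}\cE^2 .
\]
We choose $K_0$ large and then $z$ small. This proves (iii). \qed

\appendix

\section{Fourier estimates}

We use the unitary Fourier transform and write $\omega(q)=4\sin^2(q/2)$. A \emph{restriction} of a function on $T^k$ is obtained by setting $y_l=y_i+c$, for some $i\ne l$ and $c\in\{0,1\}$.

\begin{lemma}\label{lem:fourier}
Let $M\ge z^{-1/2}$ and let $U$ be a function on $T^k$. Let $U'$ be a restriction of $U$, and $U''$ a restriction of $U'$. For every variable $j$ of $U'$,
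\begin{gather}
\big\||\nabla_j|^{1/2}U'\big\|\le C\|\nabla U\|,\label{eq:t1}\\
\|U''\|^2\le C\log(1/z)\big(z\|U\|^2+\|\nabla U\|^2\big).\label{eq:t2}
\end{gather}
If $h$ is translation invariant on $T^k$, then
\begin{equation}\label{eq:t3}
\Big|\Big\la\sum_j\delta_jh,U\Big\ra\Big|\le Ck^2\|\nabla h\|\|\nabla U\| .
\end{equation}
\end{lemma}

\begin{proof}
Up to phases, $\widehat{U'}(p,q')=M^{-1/2}\sum_q\widehat U(p-q,q,q')$, where $q'$ stands for the untouched wave numbers. Let $\Omega$ be the sum of $\omega$ over $p$ and the entries of $q'$. The symbol of $\|\nabla U\|^2$ is at least $(\Omega+\omega(q))/3$. If $\Omega\neq0$, then $\Omega\ge cM^{-2}$, so that
\[
M^{-1}\sum_q(\Omega+\omega(q))^{-1}\le C\Omega^{-1/2}.
\]
The Cauchy--Schwarz inequality gives \eqref{eq:t1}. In the same way, \eqref{eq:t2} follows from
\[
M^{-2}\sum_{q_1,q_2}(z+\omega(q_1)+\omega(q_2))^{-1}\le C\log(1/z).
\]

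On the support of $\widehat h$, the wave numbers $q_j\in[-\pi,\pi]$ have their sum in $2\pi\Z$. If this sum is zero, then $|\sum\sin q_j|=|\sum(\sin q_j-q_j)|\le C\sum\omega(q_j)$. Otherwise $\sum q_j^2\ge4\pi^2/k$, so $|\sum\sin q_j|\le k\le Ck^2\sum\omega(q_j)$. This proves \eqref{eq:t3}.
\end{proof}

\begin{lemma}\label{lem:disc}
For every lattice kernel $G$ of degree at most $\nb$,
\begin{gather*}
|b_T(f^\flat,G)-b(f,\sP G)|\lesssim\|\nabla f\|\|\nabla G\|,\\
\Big|\alpha^2\sum_xG_2(x,x+1)-w(\sP G)\Big|\lesssim\sqrt M\,\|\nabla G\|,\\
\Big|\alpha^2\sum_xf^\flat_2(x,x+1)-w(f)\Big|\lesssim\sqrt M\,\|\nabla f\| .
\end{gather*}
\end{lemma}

\begin{proof}
Restrictions do not increase lattice norms. After a summation by parts if necessary,
\[
|b_T(h,G)|\lesssim\min\{\|h\|\|\nabla G\|,\|\nabla h\|\|G\|\}.
\]
We have $\|G-\sP G\|\le C\|\nabla G\|$. Together with Lemma \ref{lem:flat}(c), this allows us to replace $b_T(f^\flat,G)$ by $b_T(\sP f,\sP G)$.

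On the range of $\sP$ there is no aliasing. Let $q,q'$ be the wave numbers of the two contracted variables. The symbols of $b_T$ and $b$ differ by at most $C|q+q'|(|q|+|q'|)$. The Cauchy--Schwarz inequality in $q$, at fixed $q+q'$, allows us to pass to $b(\sP f,\sP G)$.

It remains to bound $b(h,\sP G)$, where $h=f-\sP f$. We have $\|h\|+\|\sC h\|\lesssim\|\nabla f\|$, while $\|\partial_1\sC\sP G_n\|\le C\|\nabla G_n\|$. We conclude after an integration by parts in the first term of $b$.

For the second inequality, replace $G$ by $\sP G$, and then $(x,x+1)$ by $(x,x)$. Each step costs at most $C\sqrt M\,\|\nabla G\|$, and $\sum_x\sP G_2(x,x)=\int\sC\sP G_2$. The third inequality follows in the same way from Lemma \ref{lem:flat}(c) and $|w(h)|\le C\sqrt M\,\|\sC h_2\|$.
\end{proof}

\section{Proof of Lemma \ref{lem:ext}}\label{app:B}

The orthogonal projection on polynomials of degree at most $\nb$ commutes with the exchanges and with the $\Pi_n$. So we may assume that $F$ is such a polynomial. Let $F'$ be the average of $F$ over the permutations of the sites which preserve every block.

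A permutation of one block is a product of at most $2R^2$ exchanges within that block, and the averages over different blocks are commuting projections. Therefore
\[
\|F-F'\|^2\le4R^4\cD(F).
\]
This gives (a). With \eqref{eq:deg}, it also gives $\cD(F')\lesssim\cD(F)$.

For distinct $y_j$, the number $\la H_{\fp,y},F'\ra$ depends only on the blocks containing the $y_j$. We extend it to the unique function $U^\fp$ on $T^k$ with this property. This gives (b).

By orthogonality, for any square integrable $Y$,
\begin{equation}\label{eq:bessel}
\sum_{y\text{ distinct}}\la H_{\fp,y},Y\ra^2\le k!\prod_jm_j!\,(\alpha)_{m_j}\,\|Y\|^2\le n!\,\alpha^n\,\nb^{3d(\fp)}\|Y\|^2 .
\end{equation}
In each product of blocks, at least half of the tuples are distinct. Applying \eqref{eq:bessel} to $Y=\Pi_nF'$ gives (d).

Finally, $\nabla_jU^\fp(y)$ vanishes unless $y_j=x$ is the last site of a block. It then depends on the other variables only through their blocks. In each product of blocks, at least half of the choices of these variables are distinct and avoid $\{x,x+1\}$. For such choices,
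\[
\nabla_jU^\fp(y)=\la H_{\fp,y},F'\circ s_x-F'\ra .
\]
We apply \eqref{eq:bessel} to $Y=F'\circ s_x-F'$ and sum over $x$. This proves (c). \qed

\end{document}
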